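# MinHash for convex bodies in polynomial time, and spherical cubes in almost linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** MinHash samples a uniform point from a set, using shared randomness, so that two sets give the same point with probability equal to their Jaccard similarity. We show that, up to any fixed additive error, this can be done in polynomial time for convex bodies in $\mathbb R^d$ given by membership oracles. We also give an almost linear time correlated sampler for product distributions whose disagreement probability does not degrade with the dimension. It yields a $\mathbb Z^d$-periodic tiling with the optimal surface area $O(\sqrt d)$ in which a point is located in time $d^{1+o(1)}$. This gives sample-optimal replicable mean estimation in polynomial time, answering the main open question of Hopkins, Impagliazzo, Kane, Liu and Ye. The main tool is a smoothly weighted bottom-$k$ sketch that is unbiased and almost preserves Hellinger distance.

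## 1. Introduction

### Previous results

**Hashing geometric sets.** The Jaccard similarity of two sets is $J(K_1,K_2)=\operatorname{vol}(K_1\cap K_2)/\operatorname{vol}(K_1\cup K_2)$. Broder's MinHash [Bro97] attains collision probability $J$ by hashing every element. Gudmundsson and Pagh [GP17] asked how to avoid this enumeration for geometric sets. They obtained collision probability $J\pm\varepsilon$ for histograms, and for planar polygons (with fuzzy boundaries) that are dense in a common square.

Their polygon method, like the later PolyMinHash [P25], filters points of a common box. In $\mathbb R^d$ this costs about $\operatorname{vol}(\text{box})/\operatorname{vol}(K)$, which is exponential in $d$. Even for translates of one ball, MinHash is the ball-carving partition [C+98], whose standard implementation takes exponential time.

**Correlated sampling.** Two parties with shared randomness can sample from distributions at total variation distance $\delta$ and disagree with probability at most $2\delta/(1+\delta)$ [KT02, Hol07]. This is optimal [B+20]. For distributions on strings of length $n$, these samplers take time exponential in $n$. Sampling one coordinate at a time is efficient, but can lose a factor $\sqrt n$ even for product distributions.

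**Spherical cubes.** Kindler, O'Donnell, Rao and Wigderson [KORW08] constructed a random rounding $\mathbb R^d\to\mathbb Z^d$ that separates $x$ from $y$ with probability at most $2\pi|x-y|$. It corresponds to a $\mathbb Z^d$-tile of surface area $O(\sqrt d)$. The rounding takes exponential time. Convex tiles of small surface area are studied in [NR23, P26]. We know of no polynomial-time point location for them.

Hopkins et al. [H+24] proved that efficient tilings of small surface area are equivalent to efficient replicable mean estimation. For $\ell_2$ error $\alpha$ and replicability parameter $\rho$, they showed that the sample complexity is $\Theta(d^2/(\alpha\rho)^2)$. Their best polynomial-time algorithm, based on lattices of Micciancio [Mic04], uses
$$O\!\left(\frac{d^3}{(\alpha\rho)^2}\cdot\frac{\log\log d}{\log d}\right)$$
samples. They left the construction, or hardness, of efficient isoperimetric tilings as their main open question.

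### New results

Write $|\cdot|$ for the Euclidean norm and $h(P,Q)=\|\sqrt P-\sqrt Q\|_2$ for Hellinger distance. A *random map* uses the same randomness on all inputs.

**Theorem 1 (convex bodies).** Let $0<r\le1$, $0<\varepsilon\le 1/2$ and $L=d/(r\varepsilon)$. Consider convex bodies $K$ in the unit ball of $\mathbb R^d$, each given by a membership oracle and the centre of a ball of radius $r$ inside it. There is a random map $H$ such that:

1. the law of $H(K)$ is within total variation distance $\varepsilon$ of uniform on $K$;
2. $\big|\Pr[H(K_1)=H(K_2)]-J(K_1,K_2)\big|\le\varepsilon$ for all $K_1,K_2$;
3. $H(K)$ is computed in time $L^{O(1)}\exp\big(O(\varepsilon^{-6}\sqrt{\log L})\big)$.

For fixed $\varepsilon$ the time is polynomial in $d/r$, with an exponent that does not depend on $\varepsilon$.

**Theorem 2 (correlated sampling).** Let $n\ge2$ and $0<\varepsilon\le1$. For each class below there is a random map $C$ such that $C(P)$ has law exactly $P$ and, with $\delta=\mathrm{TV}(P,Q)$,
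$$\Pr[C(P)\ne C(Q)]\ \le\ \frac{2\delta}{1+\delta}+\varepsilon\,h(P,Q)\ \le\ (2+\varepsilon)\,h(P,Q).$$

* (a) Product distributions on $\Sigma^n$, in time $n|\Sigma|\exp\big(O(\varepsilon^{-1}\sqrt{\log n})\big)$.
* (b) Arbitrary distributions on $\{0,1\}^n$, given an oracle for the law of the next bit conditioned on a prefix, in time $\exp\big(O(\varepsilon^{-1}\log^{3/2}n)\big)$.

**Theorem 3 (spherical cubes).** Let $d\ge2$ and $0<\varepsilon\le1$. There is a random map $R:\mathbb R^d\to\mathbb Z^d$, computed in time $d\exp\big(O(\varepsilon^{-1}\sqrt{\log d})\big)$, such that for all $x,y\in\mathbb R^d$ and $z\in\mathbb Z^d$,
$$R(x+z)=R(x)+z,\qquad \|R(x)-x\|_\infty<1,\qquad \Pr[R(x)\ne R(y)]\le(2+\varepsilon)\pi|x-y|.$$
The tile $R^{-1}(0)$ has expected surface area (De Giorgi perimeter) $O(\sqrt d)$.

An algorithm is *$\rho$-replicable* if two runs with independent samples and the same internal randomness agree with probability at least $1-\rho$.

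**Corollary 4.** For distributions on $\mathbb R^d$ with covariance at most the identity, the mean can be estimated $\rho$-replicably in polynomial time, with failure probability at most $\rho$. Error $\alpha$ in $\ell_2$ takes $O(d^2/(\alpha\rho)^2)$ samples, and error $\alpha$ in $\ell_\infty$ takes $O(d/(\alpha\rho)^2)$ samples.

The first bound matches the lower bound of [H+24]. The second matches theirs up to logarithmic factors.

**Model.** Time counts oracle calls and operations on real numbers, including elementary functions and the Gaussian distribution function. We first describe the algorithms with tables of independent random numbers. Section 8 replaces the tables by short seeds and discusses precision.

### Approach

Lemma 6 replaces any distribution by a random one with $\exp(O(\kappa^{-1/2}))$ atoms. The replacement is unbiased, and it increases squared Hellinger distances by a factor of at most $e^\kappa$ in expectation. We build a high-dimensional distribution in stages and sparsify after each stage. We select a single point only once, at the end. For convex bodies, we generate a uniform point by $O_\varepsilon(\log L)$ steps with product transitions, in a way that almost preserves relative entropy.

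Several ingredients are borrowed: bottom-$k$ sketches [CK07], merge-and-reduce [BS80], and the use of Hellinger distance and $\sin^2$ densities in correlated sampling [B+08, KORW08]. We also use stochastic localization [Eld13, EM22], driven by a shared Brownian motion as in [EMS22].

## 2. Preliminaries

The *affinity* of two probability measures is $A(P,Q)=\int\sqrt{dP\,dQ}=1-h^2(P,Q)/2$. We use these standard facts:

* $\mathrm{TV}\le h\le\sqrt{2\,\mathrm{TV}}$.
* $h^2$ is subadditive over products.
* Applying the same map to $P$ and $Q$ does not decrease $A$.
* $|A(P,Q)-A(P',Q)|\le h(P,P')$, by Cauchy–Schwarz.
* $A(P,Q)\ge\exp(-\mathrm{KL}(P\|Q)/2)$, by Jensen.

The final selection is the usual exponential race (see [MJ18]). Give each element $x$ of a countable set an independent $\mathrm{Exp}(1)$ variable $E_x$. For a nonzero, finitely supported $w\ge0$, let $\mathrm{Race}(w)=\arg\min_x E_x/w(x)$. It has law $w/\|w\|_1$ and does not change when $w$ is scaled.

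**Lemma 5.** $\Pr[\mathrm{Race}(w)\ne\mathrm{Race}(w')]\le\|w-w'\|_1/\|\max(w,w')\|_1$. For probability vectors at total variation distance $\delta$, the bound equals $2\delta/(1+\delta)$.

*Proof.* Put $w^-=\min(w,w')$ and $w^+=\max(w,w')$. Consider the event that $E_x/w^-(x)<E_y/w^+(y)$ for all $y\neq x$. It has probability at least $w^-(x)/\|w^+\|_1$, and it makes $x$ win both races. These events are disjoint, so we may sum over $x$. ∎

## 3. A sketch that almost preserves Hellinger distance

An *$(M,\lambda)$-sketch* for a class of finitely supported distributions on a countable set is a random map $P\mapsto\tilde P$. Here $\tilde P$ is a probability distribution on at most $M$ atoms of $P$, and for all $P,Q$ in the class,
$$\mathbb E\,\tilde P=P,\qquad \mathbb E\,h^2(\tilde P,\tilde Q)\le\lambda\,h^2(P,Q).$$

**Lemma 6.** For $0<\kappa\le1$, the class of all finitely supported distributions on a countable set has an $(M,e^\kappa)$-sketch $S$ with $M=\exp(O(\kappa^{-1/2}))$. Computing $Sp$ takes $O(M\,|\operatorname{supp}p|)$ operations.

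*Proof.* **Construction.** Put $W=\sqrt{26/\kappa}>5$ and $M=1+\lceil256W^7e^{2W}\rceil$. Define
$$\beta(\ell)=\begin{cases}0&\ell\le0,\\ \ell&0\le \ell\le W,\\ 2W-\ell&W\le \ell\le2W-2,\\ 2e^{-(\ell-2W+2)/2}&\ell\ge2W-2.\end{cases}$$

Give each element $a$ an independent unit-rate Poisson process $u_{a,1}<u_{a,2}<\cdots$. On input $p$, the point $(a,k)$ has label $a$ and arrives at time $u_{a,k}/p(a)$. Let $t_1\le\dots\le t_{M+1}$ be the first arrival times and $a_1,\dots,a_{M+1}$ their labels. For $j\le M$ set
$$\ell_j=\log(t_{M+1}/t_j),\qquad v_j=t_j^{-1/2}\beta(\ell_j),\qquad Sp=\frac{\sum_{j\le M}v_j^2\,\delta_{a_j}}{\sum_{j\le M}v_j^2}.$$
Break ties in a fixed order, and return $\delta_{a_1}$ in the null event that all $v_j$ vanish. Only points with $k\le M+1$ matter, which gives the running time.

By superposition, the arrival times form a unit-rate Poisson process. The labels are i.i.d. with law $p$ and independent of the times. The weights depend only on the times, so $\mathbb E\,Sp=p$. Also, $\ell_1,\dots,\ell_M$ in random order are i.i.d. $\mathrm{Exp}(1)$.

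**A path from $p$ to $q$.** Let $p\ne q$ and $\theta=\arccos A(p,q)\in(0,\pi/2]$. Let $\sqrt{p_\tau}$, for $\tau\in[0,1]$, traverse the great-circle arc from $\sqrt p$ to $\sqrt q$ at speed $\theta$. For $0<\tau<1$, the function $s(a)=\partial_\tau\log p_\tau(a)$ satisfies
$$\sum_ap_\tau(a)s(a)=0,\qquad\sum_ap_\tau(a)s(a)^2=4\theta^2.\tag{1}$$

Let $v(\tau)$ be the vector of weights $v_j$ on input $p_\tau$, indexed by the points $(a,k)$ and zero on all later arrivals. The reciprocal arrival times $p_\tau(a)/u_{a,k}$ are smooth in $\tau$. The $(M+1)$-st largest of them is Lipschitz and bounded away from zero. Since $\beta$ is Lipschitz and vanishes for $\ell\le0$, the vector $v(\tau)$ is Lipschitz on $[0,1]$.

The vector $v(\tau)$ vanishes only if the first $M+1$ arrivals tie. A tie among three points requires three distinct labels, and places two ratios of their $u$-values on a fixed smooth plane curve. This has probability zero. So, almost surely, $v(\tau)/|v(\tau)|$ is a Lipschitz curve on the unit sphere, with speed at most $|\dot v|/|v|$.

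**The expected speed.** Fix $\tau\in(0,1)$. Almost surely the order of arrivals is locally constant and $\beta$ is differentiable at each $\ell_j$. Since $\partial_\tau\log t_j=-s(a_j)$,
$$\dot v_j=t_j^{-1/2}\Big[\big(\tfrac12\beta(\ell_j)+\beta'(\ell_j)\big)s(a_j)-\beta'(\ell_j)\,s(a_{M+1})\Big].$$
Condition on the times. By (1) and the independence of the labels, the conditional mean of $\dot v_j^2$ is $\theta^2g(\ell_j)/t_j$, where $g=(\beta+2\beta')^2+4\beta'^2$. Put $\psi(\ell)=e^\ell\beta(\ell)^2$. Since $1/t_j=e^{\ell_j}/t_{M+1}$,
$$\mathbb E\frac{|\dot v|^2}{|v|^2}=\theta^2\Lambda,\qquad\text{where }\ \Lambda=\mathbb E\,\frac{\sum_{j\le M}e^{\ell_j}g(\ell_j)}{\sum_{j\le M}\psi(\ell_j)}.$$

**The bound $\Lambda\le e^\kappa$.** Direct integration gives
$$B:=\int\beta^2=\frac{2W^3+4}{3}\le W^3,\qquad\int\beta'^2=2W-1,\qquad\int\beta\beta'=0.$$
Hence $\int g=B+8(2W-1)\le B(1+24/W^2)$.

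Let $Z$ be the average of $m=M-1$ independent copies of $\psi(\ell)$, with $\ell\sim\mathrm{Exp}(1)$. In the $j$-th term of $\Lambda$, drop $\psi(\ell_j)$ from the denominator. Independence then gives
$$\Lambda\le\frac Mm\Big(\int g\Big)\,\mathbb E\frac1Z.$$

On $[0,\infty)$ the function $\psi$ is nondecreasing, and $(1-e^{-\ell})^2\le\psi(\ell)\le e^{2W}$. Thus $\mathbb EZ=B$ and $\operatorname{Var}Z\le e^{2W}B/m$. The variable $1-e^{-\ell}$ is uniform on $[0,1]$, so the AM–GM inequality gives $\mathbb EZ^{-2}\le(1-4/m)^{-m}\le256$. By Cauchy–Schwarz,
$$\mathbb E\frac BZ=1+\mathbb E\frac{B-Z}{Z}\le1+16\sqrt{e^{2W}W^3/m}\le1+W^{-2}.$$
Since also $M/m\le1+W^{-2}$, we get $\Lambda\le e^{26/W^2}=e^\kappa$.

**Conclusion.** Let $\Theta\in[0,\pi/2]$ be the angle between $v(0)$ and $v(1)$. It is at most the length of the spherical curve, so Cauchy–Schwarz and Fubini give $\mathbb E\Theta^2\le e^\kappa\theta^2$. Merging points with the same label does not decrease affinity. Hence $h^2(Sp,Sq)\le F(\Theta^2)$, where $F(y)=2-2\cos\sqrt y$.

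The function $F$ is increasing and concave on $[0,\pi^2]$, with $F(0)=0$. Also $e^\kappa\theta^2<\pi^2$. Therefore
$$\mathbb E\,h^2(Sp,Sq)\le F(e^\kappa\theta^2)\le e^\kappa F(\theta^2)=e^\kappa h^2(p,q).\qquad∎$$

## 4. Composing sketches: proof of Theorem 2

Fix $\kappa$ and $M$ as in Lemma 6. For a distribution $P$ on pairs $(x,y)$, let $P_1$ be the law of $x$ and $P_x$ the law of $y$ given $x$.

**Lemma 7.** Let $P_1\mapsto\tilde P_1$ be an $(M,\lambda)$-sketch. For each $x$, let $P_x\mapsto\tilde P_x$ be an $(M,\lambda)$-sketch independent of the first; different $x$ may share randomness. Put $P'(x,y)=\tilde P_1(x)\tilde P_x(y)$. Then $P\mapsto SP'$, with a fresh copy of $S$, is an $(M,e^\kappa\lambda)$-sketch.

*Proof.* Independence gives $\mathbb EP'=P$. For any two joint distributions,
$$h^2(P,Q)=h^2(P_1,Q_1)+\sum_x\sqrt{P_1(x)Q_1(x)}\;h^2(P_x,Q_x).$$
Apply this identity to $P',Q'$ and take expectations. By Cauchy–Schwarz, $\mathbb E\sqrt{\tilde P_1(x)\tilde Q_1(x)}\le\sqrt{P_1(x)Q_1(x)}$. So $\mathbb Eh^2(P',Q')\le\lambda h^2(P,Q)$. Now apply Lemma 6 conditionally on $P',Q'$. ∎

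A sketch that almost preserves Hellinger distance also almost preserves total variation distance.

**Lemma 8.** Every $(M,\lambda)$-sketch with $\lambda\ge1$ satisfies
$$\mathbb E\,\mathrm{TV}(\tilde P,\tilde Q)\le\mathrm{TV}(P,Q)+\sqrt{\lambda-1}\,h(P,Q).$$

*Proof.* For $x$ in both supports, $f_x=\tilde P(x)/P(x)$ and $g_x=\tilde Q(x)/Q(x)$ are probability densities on the space of the sketch's randomness. Let $e_x$ be their Hellinger distance. Then
$$\mathbb Eh^2(\tilde P,\tilde Q)=h^2(P,Q)+\sum_x\sqrt{P(x)Q(x)}\,e_x^2,$$
so the last sum is at most $(\lambda-1)h^2(P,Q)$. Put $w(x)=\min(P(x),Q(x))$. Since $\mathrm{TV}\le h$,
$$\mathbb E\min(\tilde P(x),\tilde Q(x))\ge w(x)\,\mathbb E\min(f_x,g_x)\ge w(x)(1-e_x).$$
Sum over $x$, and use $\sum w(x)e_x\le\big(\sum w(x)e_x^2\big)^{1/2}\le\sqrt{\lambda-1}\,h(P,Q)$. ∎

*Proof of Theorem 2.* Arrange the coordinates in a balanced binary tree with $D=1+\lceil\log_2n\rceil$ levels, with an independent copy of $S$ at each node. Use Lemma 6 at the leaves and Lemma 7 at the internal nodes. The root gives an $(M,e^{\kappa D})$-sketch.

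Take $\kappa=\varepsilon^2/(8D)$. Then $e^{\kappa D}-1\le\varepsilon^2/4$ and $M=\exp(O(\varepsilon^{-1}\sqrt{\log n}))$. Let $C(P)=\mathrm{Race}(\tilde P)$, which has law $\mathbb E\tilde P=P$. The function $2\delta/(1+\delta)$ is increasing, concave and 2-Lipschitz. Lemmas 5 and 8 therefore give the stated bound.

For a product distribution, the sketch of the right half does not depend on the left half. Each node is processed once, and the total time is $n(|\Sigma|+D)M^{O(1)}$. In case (b), a node makes one call for its left half and at most $M$ calls for its right half. The total time is then $M^{O(D)}$. ∎

## 5. Spherical cubes and replicability

*Proof of Theorem 3.* Let $P_x$ be the product distribution on $b\in\{0,1\}^d$ with
$$\Pr[b_i=c]=\cos^2\big(\pi(x_i-c/2)\big),\qquad c\in\{0,1\}.$$
Let $b(x)=C(P_x)$, using Theorem 2(a). Let $R(x)$ be the integer point nearest to $x-b(x)/2$.

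No coordinate of $x-b(x)/2$ lies in $\mathbb Z+\frac12$, because the corresponding value of $b_i$ has probability zero. So $R$ is well defined and $\|R(x)-x\|_\infty<1$. Since $P_{x+z}=P_x$, we have $R(x+z)=R(x)+z$.

The map $t\mapsto(|\cos\pi t|,|\sin\pi t|)$ is $\pi$-Lipschitz, so $h(P_x,P_y)\le\pi|x-y|$. Suppose that $b(x)=b(y)$ but $R(x)\ne R(y)$. Then some $x_i-b_i(x)/2$ is within $|x_i-y_i|$ of $\mathbb Z+\frac12$. Each such value of $b_i$ has probability at most $\pi^2(x_i-y_i)^2$. Hence
$$\Pr[R(x)\ne R(y)]\le(2+\varepsilon)\pi|x-y|+2\pi^2|x-y|^2.$$
Cut the segment $[x,y]$ into $k$ equal pieces, take a union bound, and let $k\to\infty$. The quadratic term disappears.

The integer translates of $T=R^{-1}(0)$ partition $\mathbb R^d$. By periodicity,
$$\operatorname{vol}\big(T\triangle(T-v)\big)=2\operatorname{vol}\{x\in[0,1)^d:R(x)\ne R(x+v)\},$$
which has expectation at most $6\pi|v|$. For any measurable $T$ of finite volume, $t^{-1}\operatorname{vol}(T\triangle(T-tv))$ converges as $t\downarrow0$ to the variation of $1_T$ in direction $v$. The average of this variation over a standard Gaussian $v$ is $\sqrt{2/\pi}\operatorname{Per}(T)$ (see [Gal11]). Fatou's lemma gives $\mathbb E\operatorname{Per}(T)=O(\sqrt d)$. ∎

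*Proof of Corollary 4.* Let $\hat\mu$ be the mean of $m$ samples. Output $sR(\hat\mu/s)$, with $\varepsilon=1$. Two independent sample means satisfy $\mathbb E|\hat\mu-\hat\mu'|\le\sqrt{2d/m}$. So the two outputs differ with probability at most $3\pi\sqrt{2d/m}/s$.

For $\ell_2$, take $s=\alpha/(2\sqrt d)$ and $m\ge729d^2/(\alpha\rho)^2$. For $\ell_\infty$, take $s=\alpha/2$ and $m\ge729d/(\alpha\rho)^2$. In both cases the disagreement probability is at most $\rho$, and the rounding error is at most $\alpha/2$. By Chebyshev's inequality, $\hat\mu$ is farther than $\alpha/2$ from the true mean with probability at most $4d/(m\alpha^2)\le\rho$. ∎

## 6. From affinity to Jaccard similarity

Let $U_K$ denote the uniform distribution on $K$. If $I\subseteq K$ has relative volume $\alpha$, then $A(U_I,U_K)=\sqrt\alpha$. It suffices to preserve this affinity.

**Lemma 9.** Let $I=K_1\cap K_2$ and $\alpha_i=\operatorname{vol}I/\operatorname{vol}K_i$. Let $\mu_1,\mu_2$ be random finitely supported distributions with $\mathrm{TV}(\mathbb E\mu_i,U_{K_i})\le\varepsilon^8$. If $\alpha_1,\alpha_2\ge\varepsilon$, suppose also that there is a third such distribution $\mu_I$, on the same probability space, with
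$$\mathrm{TV}(\mathbb E\mu_I,U_I)\le\varepsilon^8,\qquad \mathbb E\,A(\mu_I,\mu_i)\ge\sqrt{\alpha_i}-\varepsilon^4\quad(i=1,2).$$
Then a race independent of these distributions satisfies
$$\Pr[\mathrm{Race}(\mu_1)=\mathrm{Race}(\mu_2)]=J(K_1,K_2)\pm O(\varepsilon).$$

*Proof.* Suppose first that some $\alpha_i<\varepsilon$. Then $J<\varepsilon$. A collision requires $\mathrm{Race}(\mu_i)\in I$, or an output outside its own set. This has probability at most $\varepsilon+3\varepsilon^8$.

Otherwise put $a=\mu_I1_I$ and $b_i=\alpha_i^{-1}\mu_i1_{K_i\setminus I}$. These three vectors have disjoint supports. We have $\mathbb E\sum_{x\notin I}\sqrt{\mu_I(x)\mu_i(x)}\le\mathbb E\sqrt{\mu_I(I^c)}\le\varepsilon^4$, and so
$$\mathbb E\sum_{x\in I}\Big(\sqrt{\mu_i(x)}-\sqrt{\alpha_i\mu_I(x)}\Big)^2\le2\alpha_i+\varepsilon^8-2\sqrt{\alpha_i}\,(\sqrt{\alpha_i}-2\varepsilon^4)\le5\varepsilon^4.$$
By Cauchy–Schwarz, $\mathbb E\|\mu_i1_I-\alpha_ia\|_1\le2\sqrt5\,\varepsilon^2$. Since $\alpha_i\ge\varepsilon$ and $\mathbb E\mu_i(K_i^c)\le\varepsilon^8$, the quantity
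$$\Delta=(1-\|a\|_1)+\sum_{i=1}^2\|\mu_i/\alpha_i-(a+b_i)\|_1$$
has expectation $O(\varepsilon)$.

Condition on the three distributions. We show that the collision probability is $J\pm O(\Delta)$, for which we may assume $\Delta<1/2$. By Lemma 5, replacing each $\mu_i$ by $a+b_i$ changes some outcome with probability at most $\Delta$. The races on $a+b_1$ and $a+b_2$ agree exactly when the race on $a+b_1+b_2$ is won in the support of $a$. This has probability
$$\frac{\|a\|_1}{\|a+b_1\|_1+\|a+b_2\|_1-\|a\|_1}=\frac{1\pm\Delta}{1/\alpha_1+1/\alpha_2-1\pm\Delta}=J\pm O(\Delta),$$
because $1/\alpha_1+1/\alpha_2-1=1/J\ge1$. ∎

The lemma also holds for counting measure. Apply it to the sketch in Theorem 2(b) with $\lambda\le1+\varepsilon^4$. This gives MinHash with additive error $O(\varepsilon)$ for any subsets of $\{0,1\}^n$ whose elements with a given prefix can be counted. It uses $\exp(O(\varepsilon^{-2}\log^{3/2}n))$ operations and counting queries.

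## 7. Convex bodies: proof of Theorem 1

We construct a random distribution $\mu_K$ that satisfies Lemma 9, and set $H(K)=\mathrm{Race}(\mu_K)$. Dividing $\varepsilon$ by a constant then proves the theorem.

Throughout, $I\subseteq K$ is a convex body of relative volume $\alpha\ge\varepsilon$. It stands for $K_1\cap K_2$ and is used only in the analysis.

### 7.1 Known facts

For $t\ge0$ and $y\in\mathbb R^d$, let $\pi^K_{t,y}$ have density proportional to $1_K(x)\exp(\langle y,x\rangle-t|x|^2/2)$. Let $m_K(t,y)$ be its mean. If $X\sim U_K$ and $B$ is an independent standard Brownian motion, then $\pi^K_{t,y}$ is the law of $X$ given $tX+B_t=y$.

**(F1) Sampling** [AK91, LV07]. For $K$ presented as in Theorem 1, one can sample from $\pi^K_{t,y}$ to total variation error $\gamma$ in time polynomial in $d,1/r,t,|y|,1/\gamma$. Averaging samples gives an estimate of $m_K(t,y)$ that lies in the unit ball and has expected error at most $\gamma$, again in polynomial time.

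**(F2) Regularity.** The Jacobian of $m_K(t,\cdot)$ is the covariance of $\pi^K_{t,y}$. Its norm is at most $1$ because $K$ lies in the unit ball, and at most $1/t$ by the Brascamp–Lieb inequality [BL76]. So $m_K(t,\cdot)$ is $2/(1+t)$-Lipschitz. Also $|m_K|\le1$ and $|\partial_tm_K|=\frac12|\operatorname{Cov}(X,|X|^2)|\le1$.

**(F3) Localization** ([LS01, Ch. 7], [EM22]). Let $G$ be a standard Brownian motion. The solution of
$$Z(u)=y+\int_0^um_K(t+w,Z(w))\,dw+G(u)\tag{2}$$
has the law of the process $y+uX+B_u$, where $X\sim\pi^K_{t,y}$ is independent of $B$.

Facts (F2) and (F3) also hold for $I$. Define
$$f(t)=\mathbb E\,|m_I(t,tX+B_t)-m_K(t,tX+B_t)|^2,\qquad X\sim U_I.$$
By (F3) and Girsanov's theorem for bounded drifts, $\frac12\int_0^Tf$ is the relative entropy of the law of $(tX+B_t)_{t\le T}$ with $X\sim U_I$ from its law with $X\sim U_K$. Data processing gives
$$\tfrac12\int_0^\infty f(t)\,dt\le\mathrm{KL}(U_I\|U_K)=\log(1/\alpha).\tag{3}$$

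### 7.2 A short chain with product transitions

Set
$$\eta=\varepsilon^4/10,\qquad t_j=(1+\eta^2)^j-1,\qquad s_j=\eta(1+t_j),\qquad\sigma_j^2=\eta(1-\eta)s_j.$$
Then $t_{j+1}-t_j=\eta s_j$. Let $N$ be the first index with $\sqrt{t_N}\ge4d^{3/2}/(r\varepsilon^9)$. We have $N=O(\varepsilon^{-8}\log L)$ and $t_N=L^{O(1)}$.

Take independent Brownian motions $G=(G_0,\dots,G_{N-1})$, shared by all bodies. Let $Z^K_{j,y}$ solve (2) with $t=t_j$ and noise $G_j$. Define
$$c_j^K(y)=(1-\eta)y+\eta Z^K_{j,y}(s_j),\qquad Y_0=0,\qquad Y_{j+1}=c^K_j(Y_j)+\sigma_j\xi_j,$$
where the $\xi_j$ are independent standard Gaussian vectors.

Each step looks ahead using the shared noise, moves an $\eta$ fraction of the way, and adds fresh noise. Given $G$, every transition is a product distribution. Let $\mathbb P_K$ be the joint law of $(G,Y_1,\dots,Y_N)$.

**Lemma 10.**

* (a) Under $\mathbb P_K$, the vector $Y_j$ has the law of $t_jX+B_{t_j}$ with $X\sim U_K$. The same holds with $I$ in place of $K$.
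* (b) $A(\mathbb P_I,\mathbb P_K)\ge\sqrt\alpha-4\eta$.

*Proof.* (a) The motion $G_j$ is independent of $Y_j$. Condition on $Y_j=y$ and apply (F3). The increment $Y_{j+1}-y$ has the law of $\eta s_jX$, with $X\sim\pi^K_{t_j,y}$, plus independent Gaussian noise of variance $\eta^2s_j+\sigma_j^2=\eta s_j$ per coordinate. This is the transition of $tX+B_t$ from time $t_j$ to time $t_{j+1}$. Induct on $j$.

(b) The chain rule for relative entropy gives
$$\mathrm{KL}(\mathbb P_I\|\mathbb P_K)=\sum_{j<N}\frac{\eta^2}{2\sigma_j^2}\,\mathbb E_{\mathbb P_I}\big|Z^I_{j,Y_j}(s_j)-Z^K_{j,Y_j}(s_j)\big|^2.$$
Fix $j$ and omit the subscripts of $Z$. The two solutions have the same starting point and the same noise. By (F2) and Grönwall's inequality,
$$|Z^I(s_j)-Z^K(s_j)|\le e^{2\eta}\int_0^{s_j}\big|(m_I-m_K)(t_j+u,Z^I(u))\big|\,du.$$
By (a) and (F3), under $\mathbb P_I$ the vector $Z^I(u)$ has the law of $(t_j+u)X+B_{t_j+u}$ with $X\sim U_I$. By Cauchy–Schwarz, the $j$-th term of the sum is at most
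$$\frac{\eta\,e^{4\eta}}{2(1-\eta)}\int_{t_j}^{t_j+s_j}f.$$

A time $t$ lies in $[t_j,t_j+s_j]$ exactly when $(1+t)/(1+\eta)\le(1+\eta^2)^j\le1+t$. Since $(1+\eta^2)^{1/\eta}\ge1+\eta$, this holds for at most $1+1/\eta$ indices $j$. Using (3) and $\eta\le1/10$,
$$\mathrm{KL}(\mathbb P_I\|\mathbb P_K)\le\frac{(1+\eta)e^{4\eta}}{1-\eta}\log\frac1\alpha\le(1+9\eta)\log\frac1\alpha.$$
Therefore
$$A(\mathbb P_I,\mathbb P_K)\ge(\sqrt\alpha)^{1+9\eta}\ge\sqrt\alpha-9\eta\sqrt\alpha\log(1/\sqrt\alpha)\ge\sqrt\alpha-4\eta.\qquad∎$$

### 7.3 Making the chain finite

Let $\gamma=L^{-C_0}$, where $C_0$ is a large absolute constant. Let $V$ be uniform in $[0,\gamma)^d$, and let $[y]$ be the point of the grid $V+\gamma\mathbb Z^d$ nearest to $y$.

Compute an approximation $\bar c^K_j(y)$ to $c_j^K(y)$ by applying Euler's method to (2) with $\lceil s_j/\gamma^2\rceil$ equal steps. Estimate each drift by (F1) to expected error $\gamma$. The estimator uses fresh coins for each $j$ and each Euler step, and the same coins for all $y$ and $K$. For the body $I$, use exact drifts. If a value of $G_j$ used by the method has norm above $1/\gamma$, abort and put $\bar c^K_j(y)=y$.

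Let $\bar\xi_j$ be a standard Gaussian vector with each coordinate clipped to $[-1/\gamma,1/\gamma]$. Define
$$\bar Y_0=0,\qquad\bar Y_{j+1}=\big[\bar c_j^K(\bar Y_j)+\sigma_j\bar\xi_j\big].$$

Let $\Xi$ consist of $G$, $V$ and the estimator's coins. Given $\Xi$, each transition of $\bar Y$ is a product distribution with $L^{O(1)}$ possible values per coordinate. All reachable states and Euler iterates have norm $L^{O(1)}$. So the transition from any reachable state is computed in time $L^{O(1)}$.

**Lemma 11.** For both $K$ and $I$, the laws of $(\Xi,\bar Y_1,\dots,\bar Y_N)$ and $(\Xi,[Y_1],\dots,[Y_N])$ are within total variation distance $\zeta=\eta^2/8$.

*Proof.* In this proof the exponents in $L^{O(1)}$ do not depend on $C_0$. By Doob's and Markov's inequalities, an abort or a clipping occurs with probability at most $\gamma L^{O(1)}$. At this cost we may analyse the chain without them.

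Consider one Euler step of length $u\le\gamma^2$. During it the exact solution moves by $O(\gamma\sqrt d)$ in expectation. By (F2), the step changes the expected error $e$ to at most
$$\Big(1+\frac{2u}{1+t_j}\Big)e+O(u\gamma\sqrt d).$$
The steps have total length $s_j$, so the product of the growth factors is at most $e^{2\eta}$. Hence, whenever $|\bar y-y|\le\gamma\sqrt d$,
$$\mathbb E|\bar c_j(\bar y)-c_j(y)|=O\big((1+s_j)\gamma\sqrt d\big).$$
This applies to $(\bar y,y)=([Y_j],Y_j)$, which is independent of $G_j$ and of the coins for step $j$. For $j=0$ use $\bar y=y=0$.

Gaussians with covariance $\sigma_j^2\,\mathrm{Id}$ and centres $c,\bar c$ are within total variation distance $|c-\bar c|/\sigma_j$, and $\sigma_j\ge\eta/2$. Given $\Xi$, couple the two chains by maximally coupling these Gaussians for as long as the chains agree after rounding. The probability of ever failing is at most
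$$\sum_{j<N}O\big((1+s_j)\gamma\sqrt d/\eta\big)=\gamma L^{O(1)}.$$
For large $C_0$ the total error is at most $\zeta$. ∎

### 7.4 The hash function

Include $\Xi$ in the shared randomness. Let $P^K_\Xi$ be the law of the path $(\bar Y_1,\dots,\bar Y_N)$ given $\Xi$, and identify grid points with their integer coordinates.

Sketch each transition by the product construction of Section 4, which has $D=1+\lceil\log_2d\rceil$ levels. Append the transitions one at a time using Lemma 7, with independent randomness for each $j$. With $\kappa=\eta/(D+N)$, this gives an $(M,e^\eta)$-sketch of $P^K_\Xi$, where
$$M=\exp\Big(O\big(\sqrt{(D+N)/\eta}\big)\Big)=\exp\big(O(\varepsilon^{-6}\sqrt{\log L})\big).$$

Let $\mu_K$ be the image of this sketch under the map that sends a path to $\bar Y_N/t_N$. The construction computes at most $NM$ transitions, so it takes time $(LM)^{O(1)}$. It remains to check the two hypotheses of Lemma 9.

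**Affinity.** The mean $\mathbb E_\Xi A(P^I_\Xi,P^K_\Xi)$ is the affinity between the two joint laws of $(\Xi,\bar Y)$. By Lemmas 10(b) and 11 and data processing, it is at least
$$\sqrt\alpha-4\eta-2\sqrt{2\zeta}=\sqrt\alpha-5\eta.$$
Sketching multiplies the expectation of $1-A$ by at most $e^\eta\le1+2\eta$. Passing to the endpoint does not decrease $A$. So
$$\mathbb EA(\mu_I,\mu_K)\ge\sqrt\alpha-7\eta\ge\sqrt\alpha-\varepsilon^4.$$

**Marginals.** The measure $\mathbb E\mu_K$ is the law of $\bar Y_N/t_N$, which is within $\zeta$ of the law of $[Y_N]/t_N$. Because $V$ is uniform, the rounding error $[Y_N]-Y_N$ is independent of $Y_N$. By Lemma 10(a), $[Y_N]/t_N$ therefore has the law of $X+z$, where $X\sim U_K$, the vector $z$ is independent of $X$, and $\mathbb E|z|\le2\sqrt{d/t_N}$. The same holds for $I$.

Translate $K$ so that its inner ball is centred at the origin. For $|z|\le r$, convexity gives $(1-|z|/r)K\subseteq K\cap(K+z)$. So for every $z$,
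$$\operatorname{vol}\big(K\setminus(K+z)\big)\le(d|z|/r)\operatorname{vol}K.$$
On each line parallel to $z$, a convex set loses length $\min(|z|,\text{its chord length})$ under translation by $z$. Hence $\operatorname{vol}(I\setminus(I+z))\le\operatorname{vol}(K\setminus(K+z))$. Since $\alpha\ge\varepsilon$, both $\mathrm{TV}(\mathbb E\mu_K,U_K)$ and $\mathrm{TV}(\mathbb E\mu_I,U_I)$ are at most
$$\zeta+\frac{d\,\mathbb E|z|}{r\varepsilon}\le\zeta+\frac{\varepsilon^8}{2}\le\varepsilon^8.$$

This proves part 1 of Theorem 1, and Lemma 9 gives part 2. ∎

## 8. Seeds, precision and open questions

**Short seeds.** Each copy of $S$, and the final race, reads a table of independent uniform variables indexed by strings. One execution reads at most some number $q$ of entries from a given table. Every final guarantee above follows from the joint law of two executions. That law is unchanged if the table is only $2q$-wise independent, even though the reads are adaptive, because each possible transcript involves at most $2q$ specified entries.

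For real entries and integer keys $z$, use $\sum_{i<2q}\omega_iz^i\bmod1$ with independent uniform $\omega_i$. This is $2q$-wise independent, since a nonsingular integer matrix preserves the uniform measure on the torus. For entries of finite precision, use a random polynomial over a finite field.

In Theorems 2(a) and 3, the leaf tables can be stored explicitly, and the other tables have $q=M^{O(1)}$. In Theorem 1, only $L^{O(1)}$ values from $\Xi$ are read. So the stated time bounds are preserved, and they also bound the size of the seed.

**Precision.** Theorems 2(a) and 3 do not depend on exact real arithmetic. Fix $\zeta>0$, and let "polynomial" refer to $nM|\Sigma|/\zeta$. In one call to $S$, except with probability $\zeta^2$, all uniform variables read are inverse-polynomially far from $0$ and $1$, and $\ell_1$ is at least inverse-polynomial. There $v/|v|$ has a polynomial Lipschitz constant as a function of the logarithms of the arrival times.

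Logarithmically many significant bits therefore compute the call with root-mean-square Hellinger error $O(\zeta)$. By Lemma 6 and the triangle inequality, these errors total $O(n\zeta)$ at the root. So in the bit model the sampling and disagreement guarantees hold up to an additive $O(n\zeta)$, at a polylogarithmic cost in time. This suffices for Corollary 4.

**Open questions.** Our running times are not polynomial in $1/\varepsilon$, and the error in Theorem 1 is additive. We do not know whether Theorem 2(b) can be achieved in polynomial time. Our tile is not a lattice Voronoi cell, so the lattice version of the tiling question in [Mic04] is not settled here.
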